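\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=32mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
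\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bLam}{\mathbf{\Lambda}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\oG}{\overline{G}_0}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\refl}{ref}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rk}{rk}

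\title[MMAs of log terminal threefolds]{Maximal modification algebras of\\ three-dimensional log terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Spec R$ be a three-dimensional affine variety over $\C$ of klt type. We prove that ascending chains of modifying modules over $R$, and over each of its complete local rings, have bounded length. Hence these rings admit maximal modification algebras (MMAs), and every modifying module is a summand of a maximal one. This proves the existence of MMAs for all three-dimensional canonical singularities, as conjectured by Iyama--Wemyss in the Gorenstein case and by Hirano in general. We also show that the MMAs of such a ring need not be derived equivalent: there are log terminal counterexamples of every index at least three, and a canonical one of index three.
\end{abstract}

\maketitle

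\section{Introduction}

Van den Bergh's noncommutative crepant resolutions (NCCRs) \cite{VdB} do not exist for many three-dimensional singularities. Iyama and Wemyss \cite{IW14a,IW14b} proposed a larger class of algebras, which should be related to NCCRs as minimal models are related to crepant resolutions. For a Cohen--Macaulay normal domain $R$ and a finitely generated reflexive module $M$, write
\[
\bLam_M:=\End_R(M).
\]

\begin{dfn}[\cite{IW14a}]
Let $M\in\refl R$.
\begin{itemize}
\item[(1)] $M$ is {\it modifying} if $\bLam_M\in\CM R$.
\item[(2)] A modifying module $M$ is {\it maximal modifying} ({\it MM}) if every $L\in\refl R$ with $M\oplus L$ modifying belongs to $\add M$. Then $\bLam_M$ is called a {\it maximal modification algebra} ({\it MMA}).
\end{itemize}
\end{dfn}

We write $M<M'$ if $\add M\subsetneq\add M'$. The MM modules are the modifying modules that are maximal for this order. This paper concerns the existence of MMAs in dimension three and their uniqueness up to derived equivalence.

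\subsection{Existence of MMAs}

The following conjecture is the analogue of the existence of minimal models. Its Gorenstein case goes back to \cite[Conjecture 1.8]{IW14b}.

\begin{conj}[{\cite[Conjecture 1.5]{Hir}}]\label{conj ex}
If $\Spec R$ is a normal affine threefold over $\C$ with canonical singularities, then $R$ and its completions $\widehat{R_\m}$ at maximal ideals admit MMAs.
\end{conj}

Iyama and Wemyss proved this for Gorenstein singularities whose minimal models have fibres of dimension at most one, in particular for Gorenstein terminal singularities \cite{IW14b}. Hirano proved it for terminal singularities of index two \cite[Corollaries 1.10 and 1.13]{Hir}. An MMA also exists whenever an NCCR does \cite{IW14a}. For classifications of MM modules over hypersurfaces $uv=f$ see \cite{IW18,Tom}, and for their behaviour under hyperplane sections see \cite{Eno}.

We prove the conjecture for a larger class of singularities. A normal variety $X$ is of {\it klt type} if $(X,\Delta)$ is klt for some effective $\Q$-divisor $\Delta$. Such a variety is Cohen--Macaulay, but it need not be $\Q$-Gorenstein and its singularities need not be isolated. Examples are varieties with canonical or log terminal singularities, toric varieties, and quotients of smooth affine varieties by reductive groups \cite{BGLM}.

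\begin{thm}\label{main}
Let $\Spec R$ be a three-dimensional affine variety over $\C$ of klt type, and let $A$ be either $R$ or $\widehat{R_\m}$ for a maximal ideal $\m$. There is a constant $\ell(A)$ such that every chain
\[
M^1<M^2<\cdots<M^\ell
\]
of modifying $A$-modules satisfies $\ell\le\ell(A)$. In particular, every modifying $A$-module is a direct summand of an MM module, and $A$ admits an MMA.
\end{thm}

Thus Conjecture \ref{conj ex} holds. The theorem also gives the existence of the $G$-MM modules of \cite{Hir}, that is, of maximal elements among the modifying modules that admit a $G$-equivariant structure.

\begin{cor}\label{cor G}
Let $A$ be as in Theorem \ref{main}. For every action of a finite group $G$ on the $\C$-algebra $A$, there is a $G$-MM $A$-module.
\end{cor}

\subsection{Weakly modifying modules and weighted blow-ups}

The closest earlier result is \cite[Corollary 6.12]{Hir}, which bounds the number of summands of a modifying module provided that a Gorenstein MMA is already known to exist. We obtain a bound from birational geometry instead.

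Let a finite group $G$ act on a three-dimensional complete local ring $S$. We call a $G$-equivariant reflexive module $N$ {\it weakly modifying} if the invariant part $\bLam_N^G$ is Cohen--Macaulay. Let $\beta(S,G)$ be the supremum of the numbers of non-isomorphic indecomposable summands of such modules. For a suitable stacky weighted blow-up $\cY\to[\Spec S/G]$, we extend each weakly modifying module $N$ to a reflexive sheaf $\cE$ on $\cY$ which is weakly modifying at every closed point and satisfies
\[
\mathbf{R}\Gamma(\cY,\sEnd(\cE))\cong\bLam_N^G.
\]
This leads to an inequality
\[
\beta(S,G)\le c+\sum_{y\in\Sigma}\beta(S_y,G_y),
\]
where the constant $c$ and the finite set $\Sigma$ of points of $\cY$ depend only on the blow-up (Theorem \ref{recursion}). The blow-up given by a Koll\'ar component reduces the problem to compound Du Val singularities with group actions. Further blow-ups then decrease a Tjurina number.

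Several ingredients are adapted from elsewhere. The sheaf $\cE$ is found by elementary modifications in the manner of Langton \cite{Lan}; Lemma \ref{optimal} is the existence of optimal extensions due to Chen--Sun \cite{CS}, with the same proof. Lemma \ref{surj} is a version, for sheaves of algebras and on Grothendieck groups, of Bondal--Orlov localization, for which see Mauri--Shinder \cite{MS} and, in fibre dimension two, Shen--Sun \cite{SS}. The use of Bongartz completion in Lemma \ref{regular} follows \cite{IW14a,Hir}. The passage from local to global extends \cite[Proposition 6.14]{Hir} to non-isolated singularities.

\subsection{MMAs that are not derived equivalent}

The expected uniqueness statement is the following.

\begin{conj}[{\cite[Conjecture 1.7]{Hir}}]\label{conj der}
Any two MMAs of a three-dimensional equi-codimensional Cohen--Macaulay normal domain with a canonical module are derived equivalent.
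\end{conj}

This holds for Gorenstein rings \cite[Theorem 4.16]{IW14a} and for $\Q$-Gorenstein rings of index two \cite[Corollary 1.12]{Hir}. So by Theorem \ref{main}, the MMAs of a log terminal affine threefold of index at most two form exactly one derived equivalence class. We show that the bound on the index is optimal.

\begin{thm}\label{counter}
Let $R=\C[\![x_1,x_2,x_3]\!]^G$, where $G=\frac19(1,4,7)$, or $G=\frac1{3r}(1,1,1)$ with $r\ge3$. Then $R$ has two MMAs that are not derived equivalent. Hence Conjecture \ref{conj der} fails for an isolated canonical singularity of index three, and for an isolated log terminal singularity of each index $r\ge3$.
\end{thm}

These examples are not terminal, and we do not decide Conjecture \ref{conj der} for terminal singularities of index at least three.

\subsection{Notation}

We work over $\C$. Modules are finitely generated right modules. We write $\refl_GS$ for the category of $G$-equivariant reflexive $S$-modules, and $\fl\Lambda$ for that of finite length $\Lambda$-modules. If $\Lambda$ is module-finite over a complete local ring, $|\Lambda|$ is the number of its simple modules up to isomorphism. This is the rank of $K_0(\proj\Lambda)$, so it is a derived invariant. For an object $N$ of a Krull--Schmidt category, $|N|$ is the number of its indecomposable summands up to isomorphism.

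A {\it stack} is a separated noetherian Deligne--Mumford stack. \'Etale locally on its coarse space, it is a quotient $[V/H]$ by a finite group \cite[Lemma 2.2.3]{AV}, and pushforward to the coarse space is exact on quasi-coherent sheaves.

\section{Weakly modifying modules}

\subsection{Local pairs}

A {\it local pair} $(S,G)$ consists of a three-dimensional complete local Cohen--Macaulay normal $\C$-algebra $(S,\n)$ with residue field $\C$, and a finite group $G$ acting on it by $\C$-algebra automorphisms. The action need not be faithful. The endomorphism ring of $N$ in $\refl_GS$ is $\bLam_N^G$. It is module-finite over $S^G$, so $\refl_GS$ is Krull--Schmidt and $|N|=|\bLam_N^G|$.

\begin{dfn}
We say that $N\in\refl_GS$ is {\it weakly modifying} if $H^2_\n(\bLam_N)^G=0$. Since $\bLam_N$ has depth at least two, this is equivalent to $\bLam^G_N\in\CM S^G$. We put
\[
\beta(S,G):=\sup\{\,|N|\mid N\in\refl_GS\text{ is weakly modifying}\,\}.
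\]
If $G$ is trivial, weakly modifying means modifying, and we write $\beta(S)$.
\end{dfn}

\begin{lem}\label{cover}
Let $K$ be a normal subgroup of $G$ acting freely in codimension one on $\Spec S$. Then $(-)^K\colon\refl_GS\to\refl_{G/K}S^K$ is an equivalence under which weakly modifying modules correspond. In particular, $\beta(S,G)=\beta(S^K,G/K)$.
\begin{proof}
Outside closed subsets of codimension at least two, $\Spec S\to\Spec S^K$ is a $K$-torsor. Removing such subsets does not change the categories of reflexive sheaves, so Galois descent gives the equivalence. It identifies endomorphism rings as $S^G$-algebras.
\end{proof}
\end{lem}

\subsection{Regular local pairs}

We call a local pair {\it split} if $S$ is regular and $(\n/\n^2)^G\ne0$. By linearization of the action, this means that $S=\C[\![u,v,t]\!]$, where $G$ fixes $t$ and acts linearly on $\C u\oplus\C v$.

\begin{lem}\label{regular}
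Let $(S,G)$ be a local pair with $S$ regular.
\begin{itemize}
\item[$(1)$] We have $\beta(S,G)\le\#\Irr G$.
\item[$(2)$] If $(S,G)$ is split, then every weakly modifying module is free over $S$.
\end{itemize}
\begin{proof}
Let $N$ be weakly modifying. As $N$ is reflexive, it is locally free on the punctured spectrum and has an equivariant minimal free resolution
\[
0\to P_1\xrightarrow{d}P_0\to N\to0.
\]
Let $I$ be the image of the middle map in the exact sequence
\begin{equation}\label{four}
0\to\bLam_N\to\Hom_S(P_0,N)\to\Hom_S(P_1,N)\to\Ext^1_S(N,N)\to0.
\end{equation}
The last term has finite length, and the two middle terms have depth at least two. Hence $\Ext^1_S(N,N)\cong H^1_\n(I)\hookrightarrow H^2_\n(\bLam_N)$, and so $\Ext^1_S(N,N)^G=0$.

(1) By the above, $N$ is a partial tilting module over the skew group ring $S\#G$. By Bongartz completion it is a summand of a tilting module. Therefore $|N|\le|S\#G|=\#\Irr G$.

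(2) Write $P_i=S\otimes_\C V_i$ for representations $V_i$ of $G$, and regard $d$ as a matrix. The derivation $\partial=\partial/\partial t$ commutes with $G$, so $\partial(d)\colon P_1\to P_0$ is equivariant. Its class in $\Ext^1_S(N,N)^G$ vanishes, which means that $\partial(d)=\alpha_0d+d\alpha_1$ for some $\alpha_i\in\End_S(P_i)$. Thus the ideal $J\subseteq\n$ generated by the entries of $d$ satisfies $\partial J\subseteq J$. Suppose that $P_1\ne0$. Since $d$ is locally split injective on the punctured spectrum, $J$ is $\n$-primary and contains a power of $t$. Differentiating repeatedly gives $1\in J$, a contradiction.
\end{proof}
\end{lem}

Let $y$ be a closed point of a stack $\cY$, represented by a point $v$ in a chart $[V/H]$. The {\it local pair at $y$} is
\[
(S_y,G_y):=(\widehat{\cO}_{V,v},H_v).
\]
It will be a local pair in the above sense wherever we use it. A coherent sheaf $\cE$ on $\cY$ gives a $G_y$-equivariant $S_y$-module $\cE_y$.

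\begin{rem}\label{finite}
If a finite group $H$ acts on a smooth scheme $V$ of finite type over $\C$, then $(T^*_vV)^{H_v}\ne0$ for all but finitely many closed points $v$. Indeed, a point at which this fails is isolated in the fixed locus $V^{H_v}$.
\end{rem}

\begin{lem}\label{generic}
Let $X$ be a quasi-projective threefold of klt type. There are a finite set $\Sigma\subset X$ of closed points and a smooth stack $\cX$ with coarse space $X\setminus\Sigma$, such that $\cX\to X\setminus\Sigma$ is an isomorphism in codimension one and all local pairs of $\cX$ are split.
\begin{proof}
By \cite[Corollary 1.4.3]{BCHM}, there is a small projective morphism $X'\to X$ with $X'$ $\Q$-factorial and klt. It is an isomorphism outside finitely many points of $X$. A klt variety has quotient singularities outside a closed subset of codimension at least three \cite[Proposition 9.3]{GKKP}. By Artin approximation this also holds in the \'etale topology. A variety with quotient singularities is the coarse space of a smooth stack isomorphic to it in codimension one \cite[Proposition 2.8]{Vis}. By Remark \ref{finite}, it suffices to remove finitely many further points.
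\end{proof}
\end{lem}

\section{Counting simple modules}

Throughout this section, $R$ is a complete noetherian local $\C$-algebra with residue field $\C$, and $Y\to\Spec R$ is a projective morphism whose reduced closed fibre $Z$ has dimension at most two. By the theorem on formal functions, $H^i(Y,-)$ vanishes on coherent sheaves for $i>\dim Z$.

\subsection{Euler characteristics}

Let $\cA$ be a coherent $\cO_Y$-algebra that is {\it acyclic}, meaning that $H^i(Y,\cA)=0$ for $i>0$. Put $\Lambda:=H^0(Y,\cA)$. Let $\coh_Z\cA$ be the category of coherent $\cA$-modules with set-theoretic support in $Z$. There is a homomorphism
\[
\chi\colon K_0(\coh_Z\cA)\to K_0(\fl\Lambda);\quad[\cG]\mapsto\sum_i(-1)^i[H^i(Y,\cG)].
\]

\begin{lem}\label{surj}
The map $\chi$ is surjective.
\begin{proof}
Let $V\in\fl\Lambda$, and let $P_\bullet\to V$ be a resolution by finitely generated free modules. Put $\cP_\bullet:=P_\bullet\otimes_\Lambda\cA$, so that $H^0(Y,\cP_\bullet)=P_\bullet$. The complex $P_\bullet$ is split exact at every non-maximal prime of $R$. Hence $\cP_\bullet$ is exact outside $Z$.

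Let $\cK$ and $\cI$ be the kernel and the image of $\cP_2\to\cP_1$. Since $H^0(\cI)\subseteq\Ker(P_1\to P_0)$, the map $P_2\to H^0(\cI)$ is surjective. Therefore $H^1(\cK)=0$.

The class of coherent $\cA$-modules with vanishing $H^2$ contains $\cA$. It is closed under extensions and, since $H^3=0$, under quotients. So $\cK$ has a largest submodule $\cJ$ in this class, and $\cK/\cJ$ has no nonzero submodule in the class. A section of $\cK/\cJ$ generates a quotient of $\cA$, so $H^0(\cK/\cJ)=0$. It follows that
\[
H^0(\cJ)=H^0(\cK)=\Ker(P_2\to P_1),\qquad H^1(\cJ)=H^2(\cJ)=0.
\]
Thus the bounded complex
\[
0\to\cJ\to\cP_2\to\cP_1\to\cP_0\to0
\]
has acyclic terms, and its hypercohomology is $V$, placed in degree zero. Its cohomology sheaves are supported on $Z$, because $\cJ$ contains the image of $\cP_3$. Their alternating sum is mapped by $\chi$ to $[V]$.
\end{proof}
\end{lem}

\subsection{A bound by local terms}

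For a stack $\cZ$ of finite type over $\C$, let $\oG(\cZ)$ be the quotient of $K_0(\coh\cZ)$ by the classes of sheaves of finite length. For a closed substack $\cZ'$, localization gives an exact sequence
\begin{equation}\label{loc}
\oG(\cZ')\to\oG(\cZ)\to\oG(\cZ\setminus\cZ')\to0.
\end{equation}
If $\dim\cZ\le1$, then $\oG(\cZ)$ is finitely generated. Indeed, it has one generator for each simple sheaf on the residual gerbe at the generic point of a one-dimensional component, and there are finitely many of these.

\begin{prop}\label{count}
Let $\Sigma\subset Z$ be a finite set of closed points. Let $p\colon\cY^\circ\to Y\setminus\Sigma$ be the coarse space morphism of a stack of finite type over $R$, and put $\cZ^\circ:=p^{-1}(Z\setminus\Sigma)_{\rm red}$. Assume that $\oG(\cZ^\circ)$ is finitely generated. Then there is a constant $c$ with the following property.

Let $\cA$ be an acyclic coherent $\cO_Y$-algebra such that $\cA|_{Y\setminus\Sigma}\cong p_*\sEnd(\cE)$, where $\cE\in\coh\cY^\circ$ is locally free in a neighbourhood of $\cZ^\circ$. Then
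\[
|H^0(Y,\cA)|\le c+\sum_{y\in\Sigma}|\widehat{\cA}_y|.
\]
\begin{proof}
Put $\Lambda:=H^0(Y,\cA)$. The subgroup $K_\Sigma:=\chi(K_0(\coh_\Sigma\cA))$ of $K_0(\fl\Lambda)\cong\Z^{|\Lambda|}$ has rank at most $\sum_{y\in\Sigma}|\widehat{\cA}_y|$. We bound the number of generators of $K_0(\fl\Lambda)/K_\Sigma$ independently of $\cA$.

The Serre quotient $\coh_Z\cA/\coh_\Sigma\cA$ is the category $\mathcal C$ of coherent $\cA|_{Y\setminus\Sigma}$-modules supported on $Z\setminus\Sigma$. Consider the exact functor
\[
\Phi:=p_*\sHom(\cE,-)\colon\coh_{\cZ^\circ}\cY^\circ\to\mathcal C.
\]
Over a neighbourhood of $Z\setminus\Sigma$ above which $\cE$ is locally free, the unit
\[
\cG\to p_*\sHom(\cE,p^*\cG\otimes_{p^*\cA}\cE)
\]
is an isomorphism for every coherent $\cA$-module $\cG$. This is because the assertion is local, holds for $\cG=\cA$, and both sides are right exact. Hence $\Phi$ is essentially surjective. By d\'evissage and Lemma \ref{surj}, we obtain a surjection
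\begin{equation}\label{onto}
K_0(\coh\cZ^\circ)\twoheadrightarrow K_0(\mathcal C)\twoheadrightarrow K_0(\fl\Lambda)/K_\Sigma.
\end{equation}
By assumption, the first group is generated by the simple sheaves together with a fixed finite set of classes. It remains to bound the number of distinct images of simple sheaves.

Fix finitely many charts $[V/H]$ of $\cZ^\circ$, obtained from an \'etale cover of its coarse space. A simple sheaf $\cF$ is given by a closed point $v$ of one of the charts and an irreducible representation $\rho$ of $H_v$. Its image under \eqref{onto} is the class of the $\Lambda$-module $\Hom(\cE,\cF)$. For a primitive idempotent $e\in\Lambda$, the corresponding simple module occurs in it with multiplicity
\[
\dim\Hom(e\cE,\cF)=\dim\Hom_{H_v}(e\cE|_v,\rho).
\]
Since $e\cE$ is locally free along $\cZ^\circ$, this number depends only on the chart, the subgroup $H_v$, the representation $\rho$, and the connected component of $V^{H_v}$ containing $v$. The number of such data is finite and independent of $\cA$.
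\end{proof}
\end{prop}

\section{Lifting to weighted blow-ups}

Throughout this section, $(S,G)$ is a local pair with $G$ abelian, and $\T:=G\times\Gm$.

\subsection{Rational filtrations}\label{setup}

Let $S=\fa_0\supset\fa_1=\n\supseteq\fa_2\supseteq\cdots$ be $G$-stable ideals with $\fa_i\fa_j\subseteq\fa_{i+j}$. Put $\fa_k:=S$ for $k<0$, and consider the graded rings
\[
\widetilde S:=\bigoplus_{k\in\Z}\fa_ks^{-k}\subseteq S[s^{\pm1}],\qquad B:=\widetilde S/s\widetilde S=\bigoplus_{k\ge0}\fa_k/\fa_{k+1},
\]
where $s$ has degree $-1$. The group $\T$ acts on both rings.

\begin{dfn}
The filtration $\fa_\bullet$ is {\it rational} if $\widetilde S$ is finitely generated over $S$ and $B$ is a three-dimensional Gorenstein normal domain with rational singularities.
\end{dfn}

Fix a rational filtration. A positively graded ring with rational singularities has negative $a$-invariant \cite{Fle,Wat}. Hence, for some character $\kappa$ of $G$,
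\begin{equation}\label{ainv}
\omega_B\cong B(a)\otimes\kappa\quad\text{with}\quad a\le-1.
\end{equation}
The ring $\widetilde S$ is normal, since $\widetilde S[s^{-1}]$ and $B$ are normal. Define
\[
\cY:=\bigl[\bigl(\Spec\widetilde S\setminus V(\widetilde S_{>0})\bigr)/\T\bigr],\qquad
\cZ:=\{s=0\}=\bigl[(\Spec B\setminus\{0\})/\T\bigr].
\]
The stack $\cY$ is covered by the open charts
\begin{equation}\label{chart}
\bigl[\Spec\bigl(\widetilde S/(h-1)\bigr)/(G\times\mu_m)\bigr],
\end{equation}
where $h$ is a $G$-invariant homogeneous element of degree $m>0$. Its coarse space is
\[
p\colon\cY\to Y:=\Proj\bigoplus_{k\ge0}\fa_k^G,
\]
which is projective over $S^G$ with reduced closed fibre $Z=\Proj B^G$. The complement of the Cartier divisor $\cZ$ is
\[
\cU:=[(\Spec S\setminus\{\n\})/G].
\]
We write $\cF(k):=\cF\otimes\cO_\cY(-k\cZ)$, which agrees with the shift of grading. A power of $\cO_\cY(1)$ descends to an ample line bundle on $Y$, so Serre vanishing holds for $\cO_\cY(1)$.

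The scheme $\Spec(B/(h-1))\times\Gm$ is an \'etale cover of $\Spec B[h^{-1}]$. Thus $\Spec(B/(h-1))$ is a Gorenstein surface with rational singularities. Consequently, for every closed point $y\in Z$, the local pair $(S_y,G_y)$ of $\cY$ has the following properties:
\begin{equation}\label{slice}
G_y\text{ is abelian},\quad s\text{ is semi-invariant},\quad S_y/sS_y\text{ is regular or Du Val}.
\end{equation}
Let $\Sigma\subset Z$ be the set of closed points at which $(S_y,G_y)$ is not split. It is finite. Indeed, the surfaces $\Spec(B/(h-1))$ have finitely many singular points, Remark \ref{finite} applies to their smooth loci, and an invariant cotangent vector of $S_y/sS_y$ lifts to one of $S_y$.

\begin{lem}\label{fg}
The group $\oG(\cZ)$ is finitely generated.
\begin{proof}
The domain $B$ is graded by the character group $\mathsf X$ of $\T$. The degrees of its nonzero homogeneous elements generate a subgroup $\mathsf X'$ of finite index. Take a product of nonzero homogeneous elements whose degrees generate $\mathsf X'$, and let $h$ be a $G$-invariant power of it. Then $B[h^{-1}]$ has a unit in every degree in $\mathsf X'$. Hence the category of coherent sheaves on $\{h\ne0\}\subset\cZ$ is a product of $[\mathsf X:\mathsf X']$ copies of $\fmod C$, where $C:=B[h^{-1}]^{\T}$. Here $\Spec C$ is an open subset of the normal surface $Z$, and $\oG(\Spec C)\cong\Z\oplus\Cl C$. As $\{h=0\}$ has dimension one, by \eqref{loc} it suffices to show that $\Cl Z$ is finitely generated.

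The surface $Z$ has quotient singularities by \eqref{slice}. Moreover $H^1(Z,\cO_Z)=H^2_{B_{>0}}(B)^\T=0$, since $B$ is Cohen--Macaulay. So a resolution $Z'$ of $Z$ satisfies $H^1(Z',\cO_{Z'})=0$. Its Picard group is therefore finitely generated, and it surjects onto $\Cl Z$.
\end{proof}
\end{lem}

\subsection{Optimal extensions}

We use slope stability on $\cZ$ with respect to $\cO_\cZ(1)$, normalized as follows. A coherent sheaf $\cF$ on $\cZ$ is represented by a finitely generated $\T$-equivariant $B$-module $L$. Expand its Hilbert series at $q=1$:
\[
\sum_k(\dim L_k)q^k=\frac{c_0(\cF)}{(1-q)^3}+\frac{c_1(\cF)}{(1-q)^2}+\cdots.
\]
The functions $c_0$ and $c_1$ are additive and vanish on sheaves of finite length, and $c_0$ is proportional to the rank. They take values in a discrete subgroup of $\Q$, because all these Hilbert series are integral Laurent polynomials divided by one fixed polynomial. For $\cF$ of positive rank put $\mu(\cF):=c_1(\cF)/c_0(\cF)$. Then
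\[
\mu(\cF(1))=\mu(\cF)+1,
\]
and twisting by a character of $G$ does not change $\mu$. Let $\mu_{\max}$ and $\mu_{\min}$ denote the largest and smallest slopes in the Harder--Narasimhan filtration of a torsion-free sheaf. As usual, if $\mu_{\min}(\cF)>\mu_{\max}(\cF')$, then every morphism $\cF\to\cF'$ defined outside finitely many closed points is zero.

If $\cE$ is reflexive on $\cY$, then $\cE|_\cZ$ is torsion-free. Moreover, $\cE$ is locally free at all but finitely many points of $\cZ$, because $\cY$ is regular along the regular locus of $\cZ$.

\begin{lem}[cf. \cite{CS}]\label{optimal}
For every nonzero $N\in\refl_GS$, the sheaf $N|_\cU$ has a reflexive extension $\cE$ to $\cY$ such that
\[
w(\cE):=\mu_{\max}(\cE|_\cZ)-\mu_{\min}(\cE|_\cZ)<1.
\]
\begin{proof}
Reflexive extensions exist and all have the same rank. So the values of $w$ lie in a discrete subgroup of $\Q$, and we may choose $\cE$ with $w(\cE)$ minimal. Suppose that $w(\cE)\ge1$. Let $\mu_1>\cdots>\mu_m$ be the Harder--Narasimhan slopes of $\cF:=\cE|_\cZ$, and let $\cF_1\subset\cF$ be the first step of the filtration. Since $\cF/\cF_1$ is torsion-free on $\cZ$, the sheaf $\cE':=\Ker(\cE\to\cF/\cF_1)$ is another reflexive extension. The inclusions $\cE'(1)\subset\cE(1)\subset\cE'$ give an exact sequence
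\[
0\to(\cF/\cF_1)(1)\to\cE'|_\cZ\to\cF_1\to0.
\]
Hence
\begin{align*}
\mu_{\min}(\cE'|_\cZ)&\ge\min\{\mu_m+1,\mu_1\}=\mu_m+1,\\
\mu_{\max}(\cE'|_\cZ)&\le\max\{\mu_2+1,\mu_1\}<\mu_1+1.
\end{align*}
Thus $w(\cE')<w(\cE)$, a contradiction.
\end{proof}
\end{lem}

\subsection{Lifting weakly modifying modules}

The following proposition is the main step of the proof.

\begin{prop}\label{lift}
Let $N\ne0$ be weakly modifying, let $\cE$ be as in Lemma \ref{optimal}, and put $\cB:=\sEnd(\cE)$.
\begin{itemize}
\item[$(1)$] We have $H^0(\cY,\cB)=\bLam_N^G$ and $H^i(\cY,\cB)=0$ for $i>0$.
\item[$(2)$] For every closed point $y\in Z$, the module $\cE_y\in\refl_{G_y}S_y$ is weakly modifying.
\end{itemize}
\begin{proof}
Put $\cF:=\cE|_\cZ$ and $\overline\cB:=\cB|_\cZ$. The sheaf $\overline\cB$ is torsion-free. Outside finitely many points, it agrees with the self-dual vector bundle $\sEnd(\cF)$. Since $w(\cE)<1$, for every closed point $y$ we have
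\begin{equation}\label{van0}
H^0(\cZ,\overline\cB(k))=H^0(\cZ\setminus\{y\},\overline\cB(k))=0\quad\text{for }k\le-1.
\end{equation}
By graded local duality over $B$ and \eqref{ainv}, the space $H^2(\cZ,\overline\cB(k))$ is dual to $\Hom(\overline\cB(k),\cO_\cZ(a)\otimes\kappa)$. A nonzero element of the latter gives a nonzero morphism $\cF\to\cF(a-k)\otimes\kappa$ outside finitely many points. As $a\le-1$, we obtain
\begin{equation}\label{van2}
H^2(\cZ,\overline\cB(k))=0\quad\text{for }k\ge0.
\end{equation}

(1) Consider the exact sequences
\[
0\to\cB(k+1)\to\cB(k)\to\overline\cB(k)\to0.
\]
By \eqref{van2}, the map $H^2(\cB(k+1))\to H^2(\cB(k))$ is surjective for $k\ge0$. Serre vanishing then gives $H^2(\cB)=0$. Cohomology in higher degrees vanishes because $\dim Z=2$.

By \eqref{van0}, for $k\le-1$ the map $H^i(\cB(k+1))\to H^i(\cB(k))$ is bijective if $i=0$ and injective if $i=1$. The open immersion $j\colon\cU\to\cY$ is affine, and $j_*j^*\cB$ is the union of the sheaves $\cB(k)$ with $k\le0$. Passing to the limit gives
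\[
H^0(\cB)=H^0(\cU,\cB)=\bLam_N^G,\qquad H^1(\cB)\hookrightarrow H^1(\cU,\cB)=H^2_\n(\bLam_N)^G=0.
\]

(2) Put $\cQ:=j_*j^*\cB/\cB$. The exact sequence $H^1(\cU,\cB)\to H^1(\cY,\cQ)\to H^2(\cY,\cB)$ shows that $H^1(\cY,\cQ)=0$. The sheaf $\cQ$ has an exhaustive increasing filtration with quotients $\overline\cB(-1),\overline\cB(-2),\dots$. So $H^0(\cY\setminus\{y\},\cQ)=0$ by \eqref{van0}. The exact sequence
\[
H^0(\cY\setminus\{y\},\cQ)\to H^1_y(\cQ)\to H^1(\cY,\cQ)
\]
now gives $H^1_y(\cQ)=0$. All local cohomology of $j_*j^*\cB$ at $y$ vanishes, since $j$ is affine and $y\notin\cU$. Hence $H^2_y(\cB)\cong H^1_y(\cQ)=0$. Finally, $H^2_y(\cB)=H^2_{\n_y}(\End_{S_y}(\cE_y))^{G_y}$, where $\n_y$ is the maximal ideal of $S_y$.
\end{proof}
\end{prop}

\begin{thm}\label{recursion}
Let $(S,G)$ be a local pair with $G$ abelian, equipped with a rational filtration, and let $\Sigma$ be the finite set defined in Section \ref{setup}. There is a constant $c<\infty$ such that
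\[
\beta(S,G)\le c+\sum_{y\in\Sigma}\beta(S_y,G_y).
\]
\begin{proof}
By Lemma \ref{fg} and \eqref{loc}, Proposition \ref{count} applies to $\cY^\circ:=p^{-1}(Y\setminus\Sigma)$. Let $c$ be the resulting constant. Given a weakly modifying module $N\ne0$, choose $\cE$ as in Lemma \ref{optimal} and put $\cA:=p_*\sEnd(\cE)$. By Proposition \ref{lift}\,(1), $\cA$ is acyclic and $H^0(Y,\cA)=\bLam_N^G$. By Proposition \ref{lift}\,(2) and Lemma \ref{regular}\,(2), $\cE$ is locally free at every point of $\cZ$ outside $\Sigma$. For $y\in\Sigma$, we have $\widehat\cA_y=\End_{S_y}(\cE_y)^{G_y}$, and so $|\widehat\cA_y|\le\beta(S_y,G_y)$ by Proposition \ref{lift}\,(2). Proposition \ref{count} now gives the required bound on $|N|=|\bLam_N^G|$.
\end{proof}
\end{thm}

\section{Existence of MMAs}

\subsection{Compound Du Val singularities with group actions}

We first treat the local pairs that occur in \eqref{slice}.

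\begin{prop}\label{cdv}
Let $(S,G)$ be a local pair with $G$ abelian. Assume that there is a nonzero semi-invariant $t\in\n$ such that $S/tS$ is regular or Du Val. Then $\beta(S,G)<\infty$.
\begin{proof}
We use induction on the Tjurina number $\tau$ of $S/tS$. If $\tau=0$, then $S$ is regular and Lemma \ref{regular}\,(1) applies. Assume that $\tau>0$.

{\it Step 1: an equivariant normal form.} Write $S/tS=\C[\![u,v]\!]^\Gamma$ with $\Gamma\subset\mathrm{SL}_2(\C)$ finite. The punctured spectrum of $\C[\![u,v]\!]$ is the universal \'etale cover of that of $S/tS$. So the action of $G$ lifts to an action on $\C[\![u,v]\!]$ of an extension $\widetilde G$ of $G$ by $\Gamma$. We choose $u,v$ so that this action is linear. Then $G$ preserves the grading of $\C[u,v]^\Gamma$, and we can write
\[
\C[u,v]^\Gamma=\C[x_1,x_2,x_3]/(f),
\]
where the $x_i$ and $f$ are homogeneous semi-invariants, of degrees $w_i$ and $d$ respectively. Choose a graded $G$-stable subspace $V$ with
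\[
\C[x]=(\partial_1f,\partial_2f,\partial_3f)\oplus V.
\]
As $f$ is quasi-homogeneous, $\dim V=\tau$. The top degree of $V$ is $3d-2\sum w_i$. This is less than $d$, because $d-\sum w_i$ is the $a$-invariant of $\C[u,v]^\Gamma$, which is negative.

Lift the $x_i$ to semi-invariants of $S$. Then $S=\C[\![x_1,x_2,x_3,t]\!]/(F)$ with $F\equiv f\pmod t$. The ideal $(F)$ is $G$-stable. Replacing $F$ by its isotypic component for the character of $f$, we may assume that $F$ is semi-invariant.

Let $k\ge1$, and suppose that the coefficients of $t,\dots,t^{k-1}$ in $F$ lie in $V$. Write the coefficient of $t^k$ as $g_k+\sum\xi_i\partial_if$, with $g_k\in V$ and $\xi_i\in\C[\![x]\!]$. Taking isotypic components, we may assume that $t^k\xi_i$ has the same character as $x_i$. The substitution $x_i\mapsto x_i-t^k\xi_i$ is then equivariant. It preserves the lower coefficients of $F$ and changes the coefficient of $t^k$ to $g_k$. The composites of these substitutions converge $t$-adically, so we may assume that
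\[
F=f+\sum_{k\ge1}t^kg_k,\qquad g_k\in V.
\]

If all $g_k$ vanish, then $S=\C[\![u,v,t]\!]^\Gamma$ equivariantly, where $\widetilde G$ acts on $t$ through $G$. In this case $\beta(S,G)\le\#\Irr\widetilde G$ by Lemmas \ref{cover} and \ref{regular}. So assume that some $g_k$ is nonzero.

{\it Step 2: a rational filtration.} Let $g_{k,j}$ be the component of $g_k$ of degree $j$, and put
\[
w:=\max\{(d-j)/k\mid g_{k,j}\ne0\}.
\]
This maximum exists and is positive, since $0\le j<d$. Give $x_i$ weight $w_i$ and $t$ weight $w$. The part of $F$ of lowest weight is the polynomial
\[
F_0=f+\sum_{kw+j=d}t^kg_{k,j}.
\]
We have $F_0|_{t=1}=f+g$ with $0\ne g\in V$, since the terms $g_{k,j}$ in the sum have distinct degrees.

Rescale the weights to be integers, and let $\fa_\bullet$ be the image in $S$ of the weight filtration. It is $G$-stable, its Rees algebra is finitely generated, and $B=\C[x,t]/(F_0)$. The element $t$ is regular on $B$, and $B/tB=\C[x]/(f)$ has rational singularities. By Elkik's theorem that rational singularities are stable under deformation \cite{Elk}, $B$ is normal with rational singularities near the origin. By the $\Gm$-action this holds everywhere. Thus $\fa_\bullet$ is rational.

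{\it Step 3: the Tjurina number drops.} By \eqref{slice}, Theorem \ref{recursion} and the induction hypothesis, it suffices to show that every $S_y/sS_y$ has Tjurina number less than $\tau$.

If $t$ vanishes at $y$, then $S_y/sS_y$ is regular, because $\Spec(B/tB)$ is smooth outside the origin. Otherwise, use the chart \eqref{chart} given by a $G$-invariant power $t^e$. The surface $\Spec(B/(t^e-1))$ is a disjoint union of copies of $\{f+g=0\}\subset\C^3$.

Let $J\subset\C[x]$ be the Jacobian ideal of $f+g$. The top degree forms of its three generators are the $\partial_if$, which form a regular sequence. Hence $\C[x]=J\oplus V$. Write $g=\sum_jg^{(j)}$ in homogeneous components. Euler's formula gives
\[
d(f+g)-\sum_iw_ix_i\partial_i(f+g)=\sum_j(d-j)g^{(j)},
\]
which is a nonzero element of $V$. So $f+g\notin J$, and
\[
\dim\C[x]/\bigl(J+(f+g)\bigr)<\dim V=\tau.
\]
The left hand side is the sum of the Tjurina numbers of the singular points of $\{f+g=0\}$. This completes the induction.
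\end{proof}
\end{prop}

\subsection{Complete local case}

Let $x\in X$ be a closed point of a klt variety. A {\it Koll\'ar component} over $x$ is a prime divisor $E=\pi^{-1}(x)$, where $\pi\colon X_1\to X$ is projective birational and an isomorphism over $X\setminus\{x\}$, the pair $(X_1,E)$ is plt, and $-E$ is $\Q$-Cartier and $\pi$-ample. We use the following known results.
\begin{itemize}
\item[(K1)] A Koll\'ar component over $x$ exists \cite[Lemma 1]{Xu}.
\item[(K2)] Let $X'\to X$ be a finite Galois cover with $X'$ normal, \'etale in codimension one and with a single point $x'$ over $x$. Then the normalized pullback of $\pi$ gives a Galois-invariant Koll\'ar component over $x'$ \cite{Xu}, \cite[Section 2]{LX}.
\item[(K3)] The associated graded ring of $\cO_{X,x}$ for the valuation $\mathrm{ord}_E$ is finitely generated, and its spectrum is klt; see \cite{LX} and \cite[Theorem 4.1]{XZ}.
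\end{itemize}

\begin{prop}\label{klt}
If $x$ is a closed point of a klt threefold $X$, then $\beta(\widehat\cO_{X,x})<\infty$.
\begin{proof}
After shrinking $X$, let $(X',x')\to(X,x)$ be the index one cover, with cyclic Galois group $G$. Then $S:=\widehat\cO_{X',x'}$ is Gorenstein, and $\beta(\widehat\cO_{X,x})=\beta(S,G)$ by Lemma \ref{cover}. By Theorem \ref{recursion}, \eqref{slice} and Proposition \ref{cdv}, it suffices to find a rational filtration of $(S,G)$.

By (K1) and (K2), there is a $G$-invariant Koll\'ar component $E$ over $x'$. Let $\fa_k\subset S$ be the completion of the ideal $\{\mathrm{ord}_E\ge k\}$ of $\cO_{X',x'}$. The algebra $\widetilde S$ is finitely generated, since $-E$ is relatively ample. Completion does not change the associated graded ring $B$. By (K3), $B$ is a three-dimensional normal domain with rational singularities.

It remains to show that $B$ is Gorenstein. The ring $\widetilde S$ is a Cohen--Macaulay normal domain, because so are $B$ and $\widetilde S[s^{-1}]=S[s^{\pm1}]$. Its graded canonical module becomes free after inverting $s$, as $S$ is Gorenstein and local. Since $s$ is a prime element, the map $\Cl\widetilde S\to\Cl\widetilde S[s^{-1}]$ is injective. Hence $\widetilde S$ is Gorenstein, and so is $B$.
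\end{proof}
\end{prop}

A small modification removes the $\Q$-Gorenstein assumption.

\begin{thm}\label{local}
If $x$ is a closed point of a threefold $X$ of klt type, then $\beta(\widehat\cO_{X,x})<\infty$.
\begin{proof}
We may assume that $X$ is affine. Take a small projective morphism $X'\to X$ with $X'$ klt \cite[Corollary 1.4.3]{BCHM}. Put $A:=\widehat\cO_{X,x}$ and $Y:=X'\times_X\Spec A$. Then $Y$ is normal, its closed fibre $Z$ has dimension at most one, and $U:=Y\setminus Z$ is the punctured spectrum of $A$. For a closed point $y\in Z$ we have $\widehat\cO_{Y,y}=\widehat\cO_{X',y}$.

Apply Lemma \ref{generic} to $X'$ and change the base to $Y$. This gives a finite set $\Sigma\subset Z$ and a stack $p\colon\cY^\circ\to Y\setminus\Sigma$ which is an isomorphism in codimension one and has split local pairs along $\cZ^\circ$. As $\dim\cZ^\circ\le1$, Proposition \ref{count} applies. Let $c$ be the resulting constant.

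Let $M$ be a modifying $A$-module. Let $\mathcal M$ be the reflexive extension of $M|_U$ to $Y$, and put $\cA:=\sEnd(\mathcal M)$. Since $\cA$ is reflexive and $Z$ has codimension at least two, the local cohomology sheaves $\mathcal H^i_Z(\cA)$ vanish for $i\le1$. Therefore
\[
H^0(Y,\cA)=\bLam_M,\qquad H^1(Y,\cA)\hookrightarrow H^1(U,\cA)=0.
\]
Also $H^2(Y,\cA)=0$, since $\dim Z\le1$. So $\cA$ is acyclic, and the exact sequence $H^1(U,\cA)\to H^2_Z(Y,\cA)\to H^2(Y,\cA)$ gives $H^2_Z(Y,\cA)=0$. For a closed point $y\in Z$, it follows that
\[
H^2_y(\cA)=H^0_y(\mathcal H^2_Z(\cA))\subseteq H^0(Y,\mathcal H^2_Z(\cA))=H^2_Z(Y,\cA)=0.
\]
Thus $\widehat{\mathcal M}_y$ is a modifying $\widehat\cO_{X',y}$-module.

Put $\cE:=(p^*\mathcal M)^{**}$. Then $p_*\sEnd(\cE)\cong\cA|_{Y\setminus\Sigma}$, as both are reflexive and they agree in codimension one. By Lemmas \ref{cover} and \ref{regular}\,(2), $\cE$ is locally free along $\cZ^\circ$. Proposition \ref{count} yields
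\[
|M|\le c+\sum_{y\in\Sigma}\beta(\widehat\cO_{X',y}).
\]
The right hand side is independent of $M$, and it is finite by Proposition \ref{klt}.
\end{proof}
\end{thm}

\subsection{Global case}

The singular locus may contain infinitely many closed points. The next result shows that finitely many of them detect the order on modifying modules.

\begin{prop}\label{detect}
Let $\Spec R$ be a three-dimensional affine variety of klt type. There is a finite set $\Sigma$ of maximal ideals with the following property. If $M$ and $L$ are nonzero modifying $R$-modules and $\widehat{L_\m}\in\add\widehat{M_\m}$ for all $\m\in\Sigma$, then $L\in\add M$.
\begin{proof}
Take $\Sigma$ as in Lemma \ref{generic}, and enlarge it so that it meets every curve in the singular locus. Consider the cokernel of the composition map
\[
C(M,L):=\Cok\bigl(\Hom(M,L)\otimes_R\Hom(L,M)\to\End(L)\bigr).
\]
It vanishes if and only if $L\in\add M$, and its formation commutes with flat base change.

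By assumption, $C(M,L)$ vanishes at the points of $\Sigma$, hence at the generic points of the singular curves. At every other prime of height at most two, the ring is regular and $M,L$ are nonzero free modules, so $C(M,L)$ vanishes there as well. Thus $C(M,L)$ has finite length.

Let $\m\notin\Sigma$ be a maximal ideal. Then $\widehat{R_\m}=\C[\![u,v,t]\!]^G$ for a split local pair with $G$ acting freely in codimension one. So $\widehat{R_\m}=R_0[\![t]\!]$, where $R_0:=\C[\![u,v]\!]^G$. By Lemmas \ref{cover} and \ref{regular}\,(2), every modifying $\widehat{R_\m}$-module is of the form $(\C[\![u,v,t]\!]\otimes V)^G$ for a representation $V$, and is therefore extended from $R_0$. Hence the completion of $C(M,L)$ at $\m$ is extended from $R_0$, and $t$ acts on it injectively. As it has finite length, it is zero. Thus $C(M,L)=0$.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
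It suffices to consider chains $M^1<\cdots<M^\ell$ of nonzero modifying modules. If $A=\widehat{R_\m}$, then $|M^i|$ is strictly increasing, so $\ell\le\beta(\widehat{R_\m})$. If $A=R$, take $\Sigma$ as in Proposition \ref{detect}. Then $\sum_{\m\in\Sigma}|\widehat{M^i_\m}|$ is strictly increasing, so
\[
\ell\le1+\sum_{\m\in\Sigma}\beta(\widehat{R_\m}).
\]
Both bounds are finite by Theorem \ref{local}. Hence, for any modifying module $M$, there is an MM module $M'$ with $M\in\add M'$, and $M$ is a summand of the MM module $M\oplus M'$. Taking $M=A$ gives an MMA.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor G}]
The class of modifying modules admitting a $G$-equivariant structure contains $A$. By Theorem \ref{main}, it has a maximal element.
\end{proof}

\section{MMAs that are not derived equivalent}

Throughout this section, $S=\C[\![x_1,x_2,x_3]\!]$ and $G=\frac1n(a_1,a_2,a_3)$, where $n\ge3$ and each $a_i$ is prime to $n$. Then $G$ acts freely on the punctured spectrum. The ring $R:=S^G$ is an isolated log terminal singularity, and its index is the order of
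\[
\sigma:=a_1+a_2+a_3\in\Z/n\Z.
\]
We identify $G$-equivariant modules with $\Z/n\Z$-graded modules, where $\deg x_i=a_i$ and $L(j)_i=L_{i+j}$. For $L\in\refl_GS$, put $D(L):=\Ext^1_S(L,S)$. This is a graded module of finite length.

\begin{lem}\label{compatible}
Let $L\in\refl_GS$ be weakly modifying, and let $j\in\Z/n\Z$. Then $L\oplus S(j)$ is weakly modifying if and only if $D(L)_j=D(L)_{j-\sigma}=0$.
\begin{proof}
The module $L\oplus S(j)$ is weakly modifying if and only if $H^2_\n(L^*)_j=0$ and $H^2_\n(L)_{-j}=0$. Dualizing a minimal graded free resolution $0\to P_1\to P_0\to L\to0$ gives an exact sequence
\begin{equation}\label{dual}
0\to L^*\to P_0^*\to P_1^*\to D(L)\to0.
\end{equation}
Hence $H^2_\n(L^*)\cong D(L)$. Since $\omega_S=S(-\sigma)$, local duality shows that $H^2_\n(L)_{-j}$ is dual to $D(L)_{j-\sigma}$.
\end{proof}
\end{lem}

Define $\Theta$ by the exact sequence
\[
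0\to S\xrightarrow{(x_1,x_2,x_3)}S(a_1)\oplus S(a_2)\oplus S(a_3)\to\Theta\to0.
\]
This is a non-free reflexive module of rank two, so it is indecomposable. The module $D(\Theta)$ is $\C$ in degree $0$, and $H^2_\n(\Theta)$ is $\C$ in degree $-\sigma$.

\begin{thm}\label{small MM}
Assume that $R$ has index at least three and that $a_i+a_j\ne0$ in $\Z/n\Z$ for all $i\ne j$. Put
\[
N:=\Theta\oplus\bigoplus_{j\ne0,\sigma}S(j)\quad\text{and}\quad N':=\bigoplus_{j\in\Z/n\Z}S(j).
\]
Then $N^G$ and $(N')^G$ are MM $R$-modules, with $n-1$ and $n$ non-isomorphic indecomposable summands respectively. In particular, their endomorphism rings are not derived equivalent.
\begin{proof}
By Lemma \ref{cover}, it suffices to show that $N$ and $N'$ are maximal among weakly modifying modules. For $N'$ this follows from Lemma \ref{regular}\,(1).

First we show that $N$ is weakly modifying. For $\Theta$, the sequence \eqref{four} gives an exact sequence
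\[
0\to\End_S(\Theta)\to\bigoplus_i\Theta(-a_i)\to\n\Theta\to0.
\]
Since $H^1_\n(\n\Theta)=\Theta/\n\Theta$, we obtain an exact sequence
\[
\Theta/\n\Theta\to H^2_\n(\End_S(\Theta))\to\bigoplus_iH^2_\n(\Theta)(-a_i).
\]
The first term lives in the degrees $-a_i$, and the last term in the degrees $a_i-\sigma$. By assumption, none of these degrees is zero. So $\Theta$ is weakly modifying. By Lemma \ref{compatible},
\begin{equation}\label{theta}
\Theta\oplus S(j)\text{ is weakly modifying}\quad\Longleftrightarrow\quad j\notin\{0,\sigma\}.
\end{equation}
As the modules $\Hom_S(S(i),S(j))$ are free, $N$ is weakly modifying.

Now let $N\oplus L$ be weakly modifying. Apply Lemma \ref{compatible} to $L$ and all $j\notin\{0,\sigma\}$. It shows that the degrees of $D(L)$ lie in
\[
\{0,\sigma\}\cap\{-\sigma,0\}=\{0\},
\]
where the equality holds because $2\sigma\ne0$. The $x_i$ have nonzero degrees, so they annihilate $D(L)$. Hence $D(L)\cong D(\Theta)^{\oplus m}$ for some $m\ge0$.

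The map $P_1^*\to D(L)$ in \eqref{dual} is a projective cover. Therefore $P_0^*\to P_1^*$ is the direct sum of the minimal presentation of $D(\Theta)^{\oplus m}$ and a map $Q\to0$ with $Q$ graded free. Dualizing gives $L\cong\Theta^{\oplus m}\oplus Q^*$. By \eqref{theta}, neither $S$ nor $S(\sigma)$ is a summand of $Q^*$. Thus $L\in\add N$, and $N$ is maximal.

The last assertion holds because the number of simple modules is a derived invariant.
\end{proof}
\end{thm}

\begin{proof}[Proof of Theorem \ref{counter}]
In both cases $\sigma=3$. For $\frac1{3r}(1,1,1)$, the index is $r$ and $a_i+a_j=2\ne0$. For $\frac19(1,4,7)$, the index is three and the sums $a_i+a_j$ are $5$, $8$ and $2$. So Theorem \ref{small MM} applies. The nontrivial elements of $\frac19(1,4,7)$ have age $1$, $\frac43$, $\frac53$ or $2$. Hence this singularity is canonical by the Reid--Tai criterion.
\end{proof}

\begin{rem}
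(1) The module $(N')^G\cong S$ gives an NCCR of $R$. So the existence of an NCCR does not force all MMAs to be derived equivalent when $R$ is not Gorenstein. This is consistent with \cite{IW13}, which compares NCCRs, and with \cite[Theorem 1.11]{Hir}, which compares Gorenstein MMAs. By the latter, the MMA $\End_R(N^G)$ is not Gorenstein.

(2) Modifying $S$-modules are free, so $S$ has a single $G$-MM module up to additive equivalence, whereas $R$ has at least two MM modules. Thus the density hypothesis in the bijection of \cite[Theorem 1.9]{Hir} cannot be removed.
\end{rem}

\end{document}
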